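\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\K}{\mathcal K}
\newcommand{\W}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\av}{\mathrm{av}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\title[Rigidity of generic $q_{ij}$-commutation relations]
{The von Neumann algebra of generic $q_{ij}$-commutation relations
determines the coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
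Let $a_1,\ldots,a_d$ be the Fock operators of the relations
$a_i^*a_j=\delta_{ij}+q_{ij}a_ja_i^*$, where $Q=(q_{ij})$ is real and
symmetric, and let $\M_Q$ be the von Neumann algebra generated by the
operators $a_i+a_i^*$. Fix a small $q>0$. After removing from the cube
$|q_{ij}|\le q$ a set whose relative volume is exponentially small in $d$,
we classify the factors $\M_Q$ completely: they determine $d$ and every
coefficient $q_{ij}$, up to a permutation of the indices. The same holds for
$q_{ij}$-commuting isometries. We also construct a $d$-tuple in $\M_Q$ which
every automorphism preserves up to signs, a permutation and a unitary
conjugation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A basic question about a deformation of the canonical commutation relations
is whether its operator algebras depend on the parameters. We study it for
the $q_{ij}$-CCR
\[ a_i^*a_j=\delta_{ij}1+q_{ij}a_ja_i^*,\qquad i,j=1,\ldots,d, \]
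with a real symmetric matrix $Q=(q_{ij})$, in the Fock representation of
M.~Bo\.zejko and R.~Speicher \cite{BS94}. If the diagonal of $Q$ vanishes,
the $a_i$ are $q_{ij}$-commuting isometries and generate the $C^*$-algebra
$Isom_{q_{ij}}$.

For the $C^*$-algebra generated by the $a_i$, the known results point to
stability. P.~Jorgensen, L.~Schmitt and R.~Werner \cite{JSW94} identified it
with the Cuntz--Toeplitz algebra $\mathcal{KO}_d$ when
$\max|q_{ij}|<\sqrt2-1$. A.~Kuzmin and N.~Pochekai \cite{KP17} proved for
$\max|q_{ij}|<1$ that the Fock representation of $Isom_{q_{ij}}$ is faithful
and that the fixed point algebra of the torus action does not depend on $Q$.
For constant $Q$, the Fock $C^*$-algebra is $\mathcal{KO}_d$ on the whole
interval $(-1,1)$, see \cite{Kuz23}.

The other natural algebras are the $C^*$-algebra $\A_Q$ and the von Neumann
algebra $\M_Q$ generated by the mixed $q$-Gaussians $s_i=a_i+a_i^*$. The
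latter is a factor for $d\ge2$ and $\max|q_{ij}|<1$, see \cite{SW18}. Using
the transport theorem of A.~Guionnet and D.~Shlyakhtenko \cite{GS14},
B.~Nelson and Q.~Zeng \cite{NZ16} showed that $\M_Q\simeq L(\mathbb F_d)$ if
$\max|q_{ij}|$ is below a bound depending on $d$. By the recent preprint
\cite{OAI26}, these factors do not even remember $d$.

Non-isomorphism results are available for infinitely many generators and
constant $q$. The algebras with $q\ne0$ were separated from the free ones in
\cite{BCKW23,Cas23}, and C.~Ding and Z.~Yang \cite{DY26} proved that the
factor determines $q$. Their paper is the closest earlier work. It records
that the problem with finitely many generators is open beyond the range of
the transport theorem.

In this paper we solve the isomorphism problem for generic matrices of large
finite size with small entries. For every sufficiently small $q>0$ we
describe an explicit class of matrices with $|q_{ij}|\le q$ within which
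\[ \M_Q\simeq\M_{Q'}\iff\A_Q\simeq\A_{Q'}\iff
   q'_{ij}=q_{\pi(i)\pi(j)}\ \text{for a bijection }\pi. \]
The class contains all but an exponentially small fraction of the cube
$|q_{ij}|\le q$, and likewise of its slice $q_{ii}=0$. Thus an arbitrarily
small change of a single coefficient changes the factor, although all
these $\A_Q$ sit in copies of the same algebra $\mathcal{KO}_d$. Some matrices
have to be excluded, by \cite{NZ16}. We do not determine the smallest
exceptional set, and our proof does not reach all $q<1$.

Section 2 defines the class and collects estimates for averages such as
$\frac1d\sum_i s_i\xi s_i$. These averages go back to \cite{BKS97}, and their
norm estimate for constant $q$ appears in \cite{DY26}.

In Section 3 we observe that the $s_i$ nearly satisfy a system of cubic
equations, and we correct them to an exact solution. The fourth moments of
this solution determine $Q$ locally.

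Section 4 treats the Fock space with two copies of every generator. Rotating
one copy into the other gives a malleable deformation in the sense of
S.~Popa, which was applied to $q$-Gaussians by S.~Avsec \cite{Avs11}.

In Section 5 we prove that nearby solutions of the cubic equations are
unitarily conjugate. Applied along the rotation, the same argument produces
a distinguished vector in the doubled Fock space.

In Section 6 this vector is used to show that any two generating families
from our class are close after a conjugation. The idea of locating one first
chaos relative to the other, and then using the symmetry between the two
families, is taken from \cite{DY26}. Their ideals are not available here,
since our first chaos is finite-dimensional.

Section 7 contains the classification and its consequence for automorphisms.

\section{Deformed Fock space and averaging estimates}

We write $Q=qR$, where $q>0$ is small and $R$ is a real symmetric matrix with
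entries in $[-1,1]$. The symbol $\E_i$ is the arithmetic mean over the index
$i$. For a tuple of vectors we put $\|\xi\|_\av^2=\E_i\|\xi_i\|^2$.

\begin{definition}
Let $0<\eta<\frac12$. A matrix $R$ of size $d\ge\eta^{-1}$ is
$\eta$-regular if
\begin{enumerate}
\item[(R1)] $|\E_iR_{ij}R_{ik}-\frac13\delta_{jk}|\le\eta$ for all $j,k$;
\item[(R2)] the matrix $[R_{ij}^2-\frac13]$ has operator norm at most $\eta d$;
\item[(R3)] for $0\le t\le\frac12$, every row has at most $(t+\eta)d$ entries
of modulus $\le t$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{generic}
Fix $\eta$. Let $R_{ij}$, $i<j$, be independent and uniform on $[-1,1]$, and
let the diagonal be arbitrary in $[-1,1]$. For large $d$, the matrix $R$ is
$\eta$-regular with probability at least $1-e^{-c(\eta)d}$, where $c(\eta)>0$.
\end{proposition}
\begin{proof}
Conditions (R1) and (R3) follow from Hoeffding's inequality and a union
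bound; in (R3) a finite grid of values of $t$ suffices. Put
$N=[R_{ij}^2-\frac13]$. In the same way, all off-diagonal entries of $N^2$
have modulus at most $\eta^2d/2$. Then
$\|N\|^4\le\Tr N^4\le d^3+\eta^4d^4/4$, which gives (R2).
\end{proof}

For an explicit example, take a large prime $d\equiv1\pmod4$ and let
$\sqrt3R_{ij}$ be the Legendre symbol of $i-j$. Every symmetric matrix within
$\eta/10$ of this one, entrywise, is $\eta$-regular.

\medskip\noindent\textbf{Conventions.}
We first choose $q$ small, and then $\eta$ small in terms of $q$. The letters
$C,c$ denote positive absolute constants, and $\eps$ denotes a quantity
bounded by $Cq^c$. Their values may change from line to line. If $\eps$ occurs
in a hypothesis, the constants in the conclusion may depend on those in the
hypothesis; each statement is used only a fixed number of times. The symbol
$o(1)$ denotes a quantity tending to $0$ as $\eta\to0$ with $q$ fixed,
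uniformly in all other data. In particular, it may be assumed smaller than
any fixed power of $q$. ``Regular'' means $\eta$-regular.
\medskip

For a word $\bw=w_1\ldots w_n$ let $e_\bw$ be the corresponding tensor in the
deformed Fock space $\F$, with $e_\emptyset=\Omega$, and put
$q_{i,\bw}=q_{iw_1}\cdots q_{iw_n}$. We use the operators
\begin{gather*}
a_ie_\bw=e_{i\bw},\qquad r_ie_\bw=e_{\bw i},\qquad
\kappa_ie_\bw=q_{i,\bw}e_\bw,\\
a_i^*e_\bw=\sum_{\bw=\bu i\bv}q_{i,\bu}e_{\bu\bv},\qquad
r_i^*e_\bw=\sum_{\bw=\bu i\bv}q_{i,\bv}e_{\bu\bv}.
\end{gather*}
The $\kappa_i$ are self-adjoint, and
\begin{equation}\label{rel}
\begin{gathered}
a_i^*a_j=\delta_{ij}+q_{ij}a_ja_i^*,\qquad \kappa_ir_j=q_{ij}r_j\kappa_i,\\
[a_i,r_j]=0,\qquad [a_i^*,r_j]=\delta_{ij}\kappa_i.
\end{gathered}
\end{equation}
The same relations hold with $a$ and $r$ interchanged.

By \cite{BS94}, the vacuum state $\tau$ is a faithful trace on $\M_Q$. Hence
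$L^2(\M_Q)=\F$, and $r_i+r_i^*$ is right multiplication by $s_i$. The moments
of the $s_i$ are sums over pairings of equal indices, with a factor $q_{ij}$
for each crossing. In particular,
\begin{equation}\label{four}
\tau(s_is_js_is_j)=2\delta_{ij}+qR_{ij}.
\end{equation}
We call any tuple with these moments a \emph{Gaussian family with matrix $R$}.
Subfamilies and sign changes of Gaussian families are Gaussian.

The operator $\sum a_ia_i^*$ is the sum over $k$ of the maps which move the
$k$-th letter to the front, with a weight of modulus at most $q^{k-1}$. In
positive degrees its spectrum therefore lies within $2q$ of $1$. Since it is
self-adjoint,
\begin{equation}\label{row}
\Big\|\sum a_ia_i^*-1\Big\|\le2q,\qquad \Big\|\sum r_ir_i^*-1\Big\|\le2q
\qquad\text{on }\F\ominus\mathbb C\Omega.
\end{equation}
It follows that the Gram matrix of the words of length $n$ lies between
$2^{-n}$ and $2^n$.

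\begin{definition}
Let $I$ be a set with $|I|^{-1}=o(1)$. Let $R$ be a symmetric, possibly
complex, $I\times I$ matrix with $|R_{ij}|\le2$. A real $I\times I$ matrix $p$
with $|p_{ij}|\le1$ is adapted to $R$ if
\[ \max_j\big|\E_ip_{ij}R_{ij}-\tfrac13\big|\le\eps,\qquad
   \big\|[p_{ij}R_{ij}-\tfrac13]\big\|\le\eps|I|. \]
\end{definition}

A regular matrix is adapted to itself. This remains true after an
$\eps$-fraction of the indices is deleted.

\begin{lemma}\label{avg}
Let $(s_i)$ be a Gaussian family generating $\M$.
\begin{enumerate}
\item For any operators $c_i$,
$\|\sum c_i\otimes s_i\|^2\le C\max(\|\sum c_ic_i^*\|,\|\sum c_i^*c_i\|)$.
\item Let $z_j=\sum_if_{ji}s_i$ and $z'_j=\sum_if'_{ji}s_i$, $j=1,\ldots,n$,
where the matrices $f,f'$ have norm at most $C$. Let $|\omega_j|\le1$.
On $L^2(\M)$, the operator $\xi\mapsto\E_j\omega_jz_j\xi z'_j$ is within
$Cn^{-1/2}$ of
\[ \sum_i\big(\E_j\omega_jf_{ji}f'_{ji}\big)\kappa_i. \]
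If $n^{-1}=o(1)$, it is thus within $Cq$ of
$\xi\mapsto\E_j\omega_j\tau(z_jz'_j)\,\tau(\xi)1$.
\item Let $p$ be adapted to the matrix of $(s_i)$. For every tuple $\xi$ in
$L^2$ of a tracial algebra containing $\M$,
\[ \Big\|\Big(\E_ip_{ij}s_is_j\xi_i-\frac q3\,s_j\E_is_i\xi_i\Big)_j\Big\|_\av
   \le\eps q\|\xi\|_\av . \]
The same holds with the order of all products reversed.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{row}, the row $(a_i)$ and the column $(a_i^*)$ have norm at most
$C$. This gives (1).

For (2), write $z_j=A_j+B_j$, with a bounded row $A_j=\sum f_{ji}a_i$ and a
bounded column $B_j=\sum f_{ji}a_i^*$. Let $\rho_j$ be right multiplication
by $z_j'$. Then $\E_j\omega_jA_j\rho_j$ and $\E_j\omega_j\rho_jB_j$ have norm
at most $Cn^{-1/2}$, while $[B_j,\rho_j]=\sum_if_{ji}f'_{ji}\kappa_i$.

Claim (3) bounds the norm of an element of $M_n(\M)$, $n=|I|$, so we may work
on $\F$. Up to errors $Cn^{-1/2}\|\xi\|_\av$, the row bound lets us replace
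$s_i$ by $a_i^*$, and the column bound lets us replace $s_j$ by $a_j$. By
\eqref{rel}, what remains is
\[ n^{-1}p_{jj}\xi_j+qa_j\E_i\big(p_{ij}R_{ij}-\tfrac13\big)a_i^*\xi_i, \]
which has the required size. The reversed statement is symmetric.
\end{proof}

We also need a standard form of the Cauchy--Schwarz inequality, compare
\cite{AY81}. It will be applied to columns with entries in $L^2$.

\begin{lemma}\label{cs}
Let $A_i,B_i$ belong to a semifinite von Neumann algebra and let $U,V\in L^2$.
Then
\[ |\E_i\langle A_iUB_i,V\rangle|^2\le
   \E_i\langle A_i|U^*|A_i^*,|V^*|\rangle\cdot
   \E_i\langle B_i^*|U|B_i,|V|\rangle. \]
\end{lemma}
\begin{proof}
Write $U=|U^*|^{1/2}u|U|^{1/2}$ and $V=|V^*|^{1/2}v|V|^{1/2}$ with partial
isometries $u,v$. Then
\[ |\Tr(V^*A_iUB_i)|\le
   \big\||V^*|^{1/2}A_i|U^*|^{1/2}\big\|_2\,
   \big\||U|^{1/2}B_i|V|^{1/2}\big\|_2. \]
Average over $i$ and apply the scalar Cauchy--Schwarz inequality.
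\end{proof}

\section{Exact solutions of the averaged relations}

If $p$ is adapted to $R$, Lemma \ref{avg} shows that $\E_ip_{ij}s_is_js_i$ is
almost a multiple of $s_j$. Here we perturb the $s_j$ so that a relation of
this kind holds exactly.

Identify a polynomial $x$ in the $s_i$ with the tensor $x\Omega$. By the Wick
formula \cite{Kro00}, the product $e_\bu\cdot e_\bv$ is a sum over partial
matchings between equal letters of $\bu$ and $\bv$. A matching contributes the
word of unmatched letters, with a factor $q_{ij}$ for every crossing of two
pairs or of a pair and an unmatched letter. This formula makes sense for
complex symmetric $R$ with $|R_{ij}|\le2$. Associativity, the trace property
and \eqref{rel} are polynomial identities in $R$, so they remain valid. For
complex $R$, the symbols $a_i^*,r_i^*$ denote the operators given by the
formulas of Section 2.

Let $|\cdot|$ be the undeformed tensor norm. Let $\W$ be the Hilbert space of
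series $x=\sum x_n$, with $x_n$ of degree $n$, normed by
\[ \|x\|_\W^2=\sum_n4^n(n+1)^2|x_n|^2. \]

\begin{lemma}\label{wick}
We have $\|xy\|_\W\le C\|x\|_\W\|y\|_\W$, and parts (2) and (3) of Lemma
\ref{avg} hold in $\W$. For real $R$, the operator norm satisfies
$\|x\|\le C\|x\|_\W$, so that $\W\subset\A_Q$.
\end{lemma}
\begin{proof}
Put $t=2q$. A matching with $\ell$ crossings contributes at most
$t^\ell|x_n||y_m|$ to $|x_ny_m|$. The sum of $t^\ell$ over matchings with $k$
pairs is $\binom nk_t\binom mk_t[k]_t!\le C2^k$. These matchings land in
degree $N=n+m-2k$, and
\[ 2^N(N+1)\le4^{-k}2^{n+m}\big((n+1)+(m+1)\big). \]
Since $\sum2^n|x_n|\le C\|x\|_\W$, Young's inequality and summation over $k$
give the first claim.

The rows $(a_i),(r_i)$ and the columns $(a_i^*),(r_i^*)$ are bounded by $C$ on
$\W$. Together with \eqref{rel}, this is all that the proof of Lemma
\ref{avg} used. Finally, for real $R$ and polynomial $x$,
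$\|x\|=\lim_k\tau((x^*x)^k)^{1/2k}\le C\|x\|_\W$.
\end{proof}

\begin{theorem}\label{exist}
Let $p$ be adapted to $R$. There are $X_j,\Lambda,\Gamma\in\W$ and
$\mu_j\in\mathbb C$ such that, for all $j\in I$,
\begin{equation}\label{eq}
\begin{gathered}
\E_ip_{ij}X_iX_jX_i=\mu_jX_j+\Lambda X_j+X_j\Gamma,\\
\E_iX_i^2=1,\qquad\tau(X_j^2)=1,\qquad\tau(X_j)=0.
\end{gathered}
\end{equation}
The elements $X_j-s_j$, $\Lambda$, $\Gamma$ have norm $o(1)$, and
$|\mu_j-q/3|\le\eps q$. The solution depends holomorphically on $R$. For real
$R$, the $X_j$ are self-adjoint and the $\mu_j$ are real. The construction
commutes with relabelling the indices and with the sign changes
$s_j\mapsto\pm s_j$.
\end{theorem}
\begin{proof}
Write $x^\circ=x-\tau(x)1$. Let $\mathcal V$ be the space of tuples
$(\delta_j)$ in $\W$ such that $\delta_j$ is supported on words containing $j$
an odd number of times and every other letter an even number of times. Let
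$\mathcal C$ be the space of triples $\gamma=(m,L,G)$, where $m\in\mathbb C^I$
and $L,G\in\W$ are supported on non-empty words containing every letter an
even number of times. For the tuples $\delta$ and $m$ we use the norm
$\|\cdot\|_\av+q^2\max_j\|\cdot\|$. Define
\[ \mathsf A\gamma=(m_js_j+Ls_j+s_jG)_j,\qquad
   \mathsf B\delta=\big((\tau(s_j\delta_j))_j,\,(\E_i\delta_is_i)^\circ,\,
   (\E_is_i\delta_i)^\circ\big). \]
Both maps have norm at most $C$. We have $s_j^2=1+e_{jj}$, and $\tau(s_j^2L)$
is $1+q_{jj}$ times the coefficient of $e_{jj}$ in $L$. Together with Lemma
\ref{avg}(2), this gives $\|\mathsf{BA}-1\|\le Cq$.

Put $X=s+\delta$, $\mu_j^0=q\E_ip_{ij}R_{ij}$ and
$H=(\E_i(s_i^2+\delta_i^2))^\circ$. Define a map
$\mathsf F=(\mathsf F_1,\mathsf F_2)$ of $\mathcal V\oplus\mathcal C$ to
itself by
\begin{align*}
\mathsf F_1(\delta,\gamma)_j&=\frac3q\big(\E_ip_{ij}X_iX_jX_i-\mu^0_jX_j\big)
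   -m_jX_j-LX_j-X_jG,\\
\mathsf F_2(\delta,\gamma)&=\mathsf B\delta
   +\tfrac12\big((\tau(\delta_j^2))_j,H,H\big).
\end{align*}
A zero of $\mathsf F$ solves \eqref{eq} with $\mu_j=\mu_j^0+\frac q3m_j$,
$\Lambda=\frac q3L$ and $\Gamma=\frac q3G$. By Lemma \ref{avg}(2),
$\mathsf F(0)=o(1)$.

We compute the derivative at $0$. The element $\delta_j$ is a multiple of $s_j$
plus terms of degree at least $3$. Hence
\[ \frac3q\big(\E_ip_{ij}s_i\delta_js_i-\mu_j^0\delta_j\big)
   =-\delta_j+\tau(s_j\delta_j)s_j+O(\eps\|\delta_j\|). \]
By Lemma \ref{avg}(3), the term
$\frac3q\E_ip_{ij}(s_is_j\delta_i+\delta_is_js_i)$ equals
$s_j\E_is_i\delta_i+(\E_i\delta_is_i)s_j$ up to an error. This error is at most
$\eps\|\delta\|_\av$ in the averaged norm, and trivially at most
$Cq^{-1}\|\delta\|_\av$ for each $j$. Therefore $\mathsf F'(0)$ is within
$\eps$ of an operator
\[ (\delta,\gamma)\mapsto
   \big(-\delta+\mathsf A(\mathsf K\delta-\gamma),\ \mathsf B\delta\big),
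   \qquad\|\mathsf K\|\le C. \]
This operator has an inverse of norm at most $C$. Indeed, the preimage of
$(f,g)$ is found from $\gamma'=(\mathsf{BA})^{-1}(g+\mathsf Bf)$,
$\delta=\mathsf A\gamma'-f$ and $\gamma=\mathsf K\delta-\gamma'$.

The map $\mathsf F$ is a cubic polynomial whose coefficients are bounded in
terms of $q$ alone. So $\id-\mathsf F'(0)^{-1}\mathsf F$ is a contraction of a
ball whose radius depends only on $q$, and its unique fixed point there has
norm $o(1)$. The iterates of $0$ are holomorphic in $R$ and converge
uniformly. Uniqueness gives self-adjointness and compatibility with
relabelling. Compatibility with signs follows from the definition of
$\mathcal V$.
\end{proof}

We call $X$ the \emph{$p$-correction} of the Gaussian family $s$.

\begin{proposition}\label{inj}
Let $S$ be regular and let $\max|R_{ij}-S_{ij}|<q$. Suppose that the
$S$-corrections of Gaussian families with matrices $R$ and $S$ have the same
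moments $\tau(X_iX_jX_iX_j)$ for all $i,j$. Then $R=S$.
\end{proposition}
\begin{proof}
The matrix $S$ is adapted to every point $R$ of the polydisc of complex
symmetric matrices with centre $S$ and radius $q$. By \eqref{four} and Theorem
\ref{exist}, the functions
\[ g_{ij}(R)=\tau(X_iX_jX_iX_j)-2\delta_{ij}-qR_{ij} \]
are holomorphic and uniformly $o(1)$ on this polydisc. The Schwarz lemma gives
$|g_{ij}(R)-g_{ij}(S)|\le o(1)\max_{k,l}|R_{kl}-S_{kl}|$. If the moments agree,
the left side equals $q|R_{ij}-S_{ij}|$. Taking the maximum over $i,j$ gives
$R=S$.
\end{proof}

\section{The doubled Fock space}

In Sections 4--6, the tracial algebra $\M$ is generated by each of two
Gaussian families: $s_1,\ldots,s_d$ with matrix $R$, and $y_1,\ldots,y_D$ with
regular matrix $S$. The Fock space notation refers to $s$. No decay of the
expansion of $y_i$ in $\F$ is assumed.

Add primed letters $1',\ldots,d'$ and put $q_{kl'}=q_{k'l'}=q_{kl}$. This gives
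an algebra $\widetilde\M\supset\M$ with Fock space $\widetilde\F$. The
rotations
\[ s_l\mapsto s_l\cos t+s_{l'}\sin t,\qquad
   s_{l'}\mapsto s_{l'}\cos t-s_l\sin t \]
preserve all moments, so they define automorphisms $\alpha_t$ of
$\widetilde\M$. Let $\K_m\subset\widetilde\F$ be the closed span of the words
with at least $m$ primed letters. Both actions of $\M$ preserve the number of
primed letters.

Let $\mathcal E=\bigcap_{l\le d}\ker r_l^*\subset\widetilde\F$, and let $P$ be
the projection onto it. The map
$\zeta\otimes e_\bw\mapsto r_{w_n}\cdots r_{w_1}\zeta$ is a unitary
$\mathcal E\otimes\F\to\widetilde\F$. It is isometric by \eqref{rel}, and it is
onto by induction on the degree. It turns $r_l$ into $1\otimes r_l$, so the
right action of $\M$ takes place on the second factor. Hence left
multiplication by $x\in\M$ becomes an element
$\theta(x)\in B(\mathcal E)\overline\otimes\M$.

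\begin{lemma}\label{expand}
For $x\in\M$ and $m=1,2$,
\begin{gather*}
\big\|(\theta(x)-PxP\otimes1)|_{\K_m}\big\|\le Cq^m\|x\|,\\
\Big\|\Big(\theta(x)-PxP\otimes1-\sum_lP[r_l^*,x]P\otimes s_l\Big)
   \Big|_{\K_1}\Big\|\le Cq^2\|x\|.
\end{gather*}
Also, $\sum_l[r_l^*,x]\otimes s_l$ has norm at most $Cq\|x\|$ on
$\K_1\otimes\F$, and $[r_l^*,x]r_{k'}=q_{lk}r_{k'}[r_l^*,x]$.
\end{lemma}
\begin{proof}
By Kaplansky's theorem we may assume that $x$ is a polynomial. All words below
are unprimed. For a monomial $x$, let $\partial_\bw$ be the sum, over all
subsequences of its factors which spell $\bw$, of the product in which each
chosen $s_l$ is replaced by $\kappa_l$. Extend this linearly in $x$, and put
$D_\bw=\sum_\bu\langle e_\bu,e_\bw\rangle\partial_\bu$. Then $D_\emptyset=x$.
Moving $r_l^*$, $r_l$ or $r_{l'}$ through a monomial with the help of
\eqref{rel}, we get
\begin{equation}\label{rec}
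\begin{gathered}
D_{l\bw}=r_l^*D_\bw-q_{l,\bw}D_\bw r_l^*,\qquad
D_{\bw l}=D_\bw r_l-q_{l,\bw}r_lD_\bw,\\
D_\bw r_{l'}=q_{l,\bw}r_{l'}D_\bw.
\end{gathered}
\end{equation}
The last identity includes the final claim of the lemma. The first one gives
$Pr_{w_1}^*\cdots r_{w_n}^*xP=PD_\bw P$. Hence
\[ \theta(x)=\sum_n\theta_n,\qquad
   \theta_n=\sum_{|\bw|=n}P\partial_\bw P\otimes e_\bw, \]
because both sides agree on the separating subspace $\mathcal E\otimes\Omega$.

Let $b_n^{(m)}$ be the largest of the norms of the operator matrices
\[ \big[D_{\bu\bv}|_{\K_m}\big]_{|\bu|=k,\,|\bv|=n-k},\qquad 0\le k\le n. \]
We estimate $\theta_n$ as in the Khintchine inequalities of \cite{Nou04}. Let
$(f_\bu)$ be the basis dual to $(e_\bu)$. Extend
$a(e_\bu)=a_{u_1}\cdots a_{u_k}$ and $a^*(e_\bu)=a_{u_1}^*\cdots a_{u_k}^*$
linearly. The Wick formula expresses left multiplication by $e_\bw$ as
\[ \sum_{\bu,\bv}\langle e_\bw,e_{\bu\bv}\rangle\,a(f_\bu)\,a^*(f_\bv). \]
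By \eqref{row}, the row $(a(f_\bu))_{|\bu|=k}$ and the column
$(a^*(f_\bu))_{|\bu|=k}$ have norm at most $C^k$. Thus
$\|\theta_n|_{\K_m}\|\le C^nb_n^{(m)}$.

The first two identities in \eqref{rec} give $b_n^{(0)}\le C^n\|x\|$. Let
$m\ge1$. By \eqref{row}, every $\xi\in\K_m$ can be written as
$\sum r_l\xi_l+\sum r_{l'}\xi_{l'}$, with $\xi_l\in\K_m$,
$\xi_{l'}\in\K_{m-1}$ and $\sum\|\xi_l\|^2+\sum\|\xi_{l'}\|^2\le4\|\xi\|^2$.
The last two identities in \eqref{rec} now yield
\[ b_n^{(m)}\le Cq^nb_n^{(m-1)}+2b_{n+1}^{(m)}. \]
Since $b_n^{(m)}=0$ for $n>\deg x$, iteration gives
$b_n^{(m)}\le(Cq^m)^n\|x\|$ for $n\ge1$ and $m=1,2$. Summing over $n$ proves
the first two estimates. The third follows from the bound on $b_1^{(1)}$ and
Lemma \ref{avg}(1).
\end{proof}

Put $O_{il}=[r_l^*,y_i]=[y_i,r_l]\in B(\F)$. These operators are self-adjoint,
and $\sum_lO_{il}^2\le C$ by \eqref{row}.

\begin{lemma}\label{marked}
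Let $\omega_i\in[-1,1]$, and let $\Phi_\omega\xi=\E_i\omega_iy_i\xi y_i$ on
$\widetilde\F$.
\begin{enumerate}
\item $\|\Phi_\omega|_{\K_m}\|\le Cq^m$ for $m=1,2$.
\item The operator $\xi\mapsto\E_i\omega_i\alpha_{\pi/2}(y_i)\xi y_i$ has norm
$o(1)$.
\item Suppose that $\langle\Phi_\omega\xi,\xi\rangle\ge q(\frac13-\eps)$ for a
unit vector $\xi\in\K_1$. Then there are $k\le d$ and a unit vector
$U\in\F\otimes L^2(\M)$ such that
\[ \E_i\omega_i\langle\sigma_iUy_i,U\rangle\ge\tfrac13-\eps,\qquad
   \sigma_i=\sum_lR_{lk}O_{il}\otimes s_l. \]
\end{enumerate}
\end{lemma}
\begin{proof}
The right multiplications $\rho(y_i)$ on $L^2(\M)$ form a Gaussian family. By
Lemma \ref{avg}(1), $\|\E_ic_i\otimes\rho(y_i)\|=o(1)$ whenever
$\|c_i\|\le C$. Taking $c_i=\omega_iPy_iP$ and using Lemma \ref{expand} gives
(1). The algebra $\alpha_{\pi/2}(\M)$ commutes with all unprimed $r_l,r_l^*$,
so it lies in $B(\mathcal E)\otimes1$. This gives (2).

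In (3) we may assume, by (1), that $\xi$ has exactly one primed letter. View
it in $(\mathcal E\cap\K_1)\otimes\F$, and put
$U_k=(r_{k'}^*\otimes1)\xi\in\F\otimes\F$. Since the unprimed $r_l^*$ vanish on
$\mathcal E$, \eqref{row} gives
\[ \xi=\sum_k(r_{k'}\otimes1)U_k+O(q),\qquad\sum_k\|U_k\|^2=1+O(q). \]
By Lemma \ref{expand},
\begin{align*}
\langle\Phi_\omega\xi,\xi\rangle
&=\E_i\omega_i\sum_l\big\langle([r_l^*,y_i]\otimes s_l)\xi y_i,\xi\big\rangle
  +O(q^2)\\
&=q\sum_k\E_i\omega_i\sum_lR_{lk}
  \big\langle(O_{il}\otimes s_l)U_ky_i,U_k\big\rangle+O(q^2).
\end{align*}
So one of the normalized vectors $U_k$ has the required property.
\end{proof}

\section{Local rigidity of the solutions}

Let $I\subset\{1,\ldots,D\}$ have $n\ge(1-\eps)D$ elements. Let $p$ be the
restriction of $S$ to $I$, and let $Y$ be the $p$-correction of
$(y_i)_{i\in I}$. In this Section averages are taken over $I$, and
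\[ \Phi_j\xi=\E_ip_{ij}y_i\xi y_i. \]
We compare $Y$ with a second solution $Z$ of \eqref{eq} in an algebra
$\mathcal P$, in two cases.
\begin{enumerate}
\item[(A)] $\mathcal P=\M$, and $Z$ is the $p$-correction of a subfamily
$(s_{\pi(i)})_{i\in I}$ to whose matrix $p$ is adapted.
\item[(B)] $\mathcal P=\widetilde\M$ and $Z=\alpha_t(Y)$.
\end{enumerate}
Let $\dist(Y,Z)$ be the infimum of $\|(Y_j\pm uZ_ju^*)_j\|_\av$ in
$L^2(\mathcal P)$, over all unitaries $u\in\mathcal P$ and all choices of
signs.

\begin{theorem}\label{local}
In case (A), if $\dist(Y,Z)\le\eps$, then $Y_j=\pm uZ_ju^*$ for one unitary
$u\in\M$ and all $j\in I$.

In case (B), if $\dist(Y,Z)=q$, then
$\langle\Phi_j\xi,\xi\rangle\ge q(\frac13-\eps)$ for some $j$ and some unit
vector $\xi\in\K_1$.
\end{theorem}
\begin{proof}
Put $\Phi_Y\xi=\E_iY_i\xi Y_i$, and define $\Phi_Z$ in the same way. These
self-adjoint operators fix $1$. By Lemmas \ref{avg}(2) and \ref{marked}(1),
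they have norm at most $Cq$ on its orthogonal complement. Moreover,
\begin{equation}\label{smooth}
\|\Phi_Y\xi\|_2+\|\Phi_Z\xi\|_2\le C\|\xi\|_1+Cq^m\|\xi\|_2,
\end{equation}
with $m=1$ in case (B) and $m=3$ in case (A). For the latter, note that
$\|x\|\le C\|x\|_2$ in degrees at most $2$, by Lemma \ref{wick}. So the
projection onto these degrees has norm at most $C$ from $L^1$ to $L^2$, and
$\|\kappa_i\|\le q^3$ in the remaining degrees. These properties, as well as
\eqref{eq}, survive conjugation and sign changes of $Z$.

\smallskip
1) \emph{The best intertwiner.} Let $\Psi\xi=\E_iY_i\xi Z_i$. For a unit
vector $v$,
\[ \|(Y_jv-vZ_j)_j\|_\av^2=2-2\langle\Psi v,v\rangle. \]
Choose the signs of the $Z_j$ so that the top of the spectrum of $\Psi$ is as
large as possible, and write it as $1-\beta^2/2$. Then
$0\le\beta\le\dist(Y,Z)$.

Suppose that $\langle\Psi v,v\rangle\ge1-\gamma^2$. Lemma \ref{cs} gives
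$\langle\Phi_Z|v|,|v|\rangle\ge1-2\gamma^2$, so $v$ is within $C\gamma$ of the
unitary in its polar decomposition. Two orthogonal vectors of this kind would
give a unitary $u=u_1^*u_2$ with $|\tau(u)|\le C\gamma$ and
$\langle\Phi_Zu,u\rangle\ge1-C\gamma^2$. This is impossible when $\gamma$ is a
small absolute constant. Hence $1-\beta^2/2$ is an eigenvalue of $\Psi$.

After conjugating $Z$, we may assume that the unit eigenvector is
$v=1+h\ge0$, with $\|h\|_2\le C\beta$. Put
\[ B_j=Y_j-Z_j,\qquad\delta_j=Y_jv-vZ_j=B_j+Y_jh-hZ_j. \]
Then $\|\delta\|_\av=\beta$ and $\|B_j\|_2\le\|\delta_j\|_2+C\beta$. Therefore
$\dist(Y,Z)\le\|B\|_\av\le C\beta$. In case (A) we are done if $\beta=0$. In
case (B) we have $\beta\ge q/C$. From now on, assume $\beta>0$. The eigenvalue
equation reads
\begin{equation}\label{gauge}
\E_iY_i\delta_i=\tfrac12\beta^2v=-\E_i\delta_iZ_i.
\end{equation}

\smallskip
2) \emph{Subtracting the equations.} Let $\mu'_j,\Lambda',\Gamma'$ be the
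multipliers of $Z$. Equations \eqref{eq} give
\begin{multline*}
\E_ip_{ij}\big(Y_iY_j\delta_i+Y_i\delta_jZ_i+\delta_iZ_jZ_i\big)
=\mu_j\delta_j+(\mu_j-\mu'_j)vZ_j\\
+\Lambda\delta_j+\delta_j\Gamma'+(\Lambda v-v\Lambda')Z_j
+Y_j(\Gamma v-v\Gamma').
\end{multline*}
Pair this identity with $\delta_j$, take real parts and average over $j$. By
Lemma \ref{avg}(3) and \eqref{gauge}, the first and third terms on the left
contribute $O(\eps q\beta^2)$. By Theorem \ref{exist} and \eqref{gauge}, the
last four terms on the right contribute $o(1)\beta^2$. Next,
$|\mu_j-\mu_j'|\le\eps q$, and $\tau(Y_j^2)=\tau(Z_j^2)$ implies
\[ 2\operatorname{Re}\langle vZ_j,\delta_j\rangle
   =\tau\big((Y_j^2-Z_j^2)(2h+h^2)\big)-\|\delta_j\|_2^2. \]
The mean modulus of this expression is at most $C\beta^2$. We conclude that
\begin{equation}\label{boch}
\E_{i,j}p_{ij}\langle Y_i\delta_jZ_i,\delta_j\rangle
\ge q\big(\tfrac13-\eps\big)\beta^2.
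\end{equation}

\smallskip
3) \emph{Replacing $Z$ by $Y$.} We claim that
\begin{equation}\label{cubic}
\big|\E_{i,j}p_{ij}\langle y_i\delta_jB_i,\delta_j\rangle\big|
\le\eps q\beta^2.
\end{equation}
Split the column $n^{-1/2}(\delta_j)_j$ into its parts with an even and with an
odd number of primed letters. In case (A) the odd part is zero. Let each of
$U,V$ be one of these parts, and put
$A_i=\operatorname{diag}_j(p_{ij})\otimes y_i\in M_n(\mathcal P)$. By Lemma
\ref{cs}, it suffices to prove $N_1N_2\le\eps q^2\beta^4$, where
\[ N_1=\E_i\langle A_i|U^*|A_i,|V^*|\rangle,\qquad
   N_2=\E_i\langle B_i|U|B_i,|V|\rangle. \]

Write $|U|=x_1+x_2$, where $x_1$ is the spectral part not exceeding
$\beta^{1/2}$. Then $\|x_2\|_1\le\beta^{3/2}$, and
\[ \E_iB_ix_1B_i\le\beta^{1/2}\E_iB_i^2,\qquad
   \E_iB_ix_2B_i\le2\Phi_Yx_2+2\Phi_Zx_2. \]
Since $\|\E_iB_i^2\|_2\le C\beta$, estimate \eqref{smooth} gives
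\[ N_2\le C(\beta^{1/2}+q^m)\beta^2. \]
Trivially $N_1\le C\beta^2$. If $\beta\le q^6$, we are in case (A), and
$N_1N_2\le Cq^3\beta^4$. So it remains to show that $N_1\le Cq^2\beta^2$ when
$\beta\ge q^6$.

Put $\varrho=|U^*|$. Its entries are even in the primed letters, because those
of $UU^*$ are. Each of $Y$ and $Z$ is uniformly within $o(1)$ of a Gaussian
family. Hence, for $f\in\mathbb C^n$,
\begin{equation}\label{bessel}
\Big\|\sum f_jY_j\Big\|+\Big\|\sum f_jZ_j\Big\|\le o(1)\sqrt n\,|f|.
\end{equation}
The same bound follows for $\|\sum f_j\delta_j\|_2$. So the normalized Gram
matrix $(\id\otimes\tau)(\varrho^2)$ has norm $o(1)$.

Let $\Pi$ be the projection onto the span of $1,y_1,\ldots,y_D$, and write
$\Pi\varrho=c_0\otimes1+\sum c_l\otimes y_l$. The matrices $c_l$ are
self-adjoint, and $\sum_{l\ge0}c_l^2\le(\id\otimes\tau)(\varrho^2)$ by
Bessel's inequality. Lemma \ref{avg}(1) gives $\|\Pi\varrho\|=o(1)$. As
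$\|\varrho\|_1=\tau(|U|)\le\beta$, we obtain
\[ \|\Pi\varrho\|_2^2\le\|\varrho\|_1\|\Pi\varrho\|=o(1). \]
On the $(j,k)$ entry, the map $\varrho\mapsto\E_iA_i\varrho A_i$ acts as
$\xi\mapsto\E_ip_{ij}p_{ik}y_i\xi y_i$. By Lemmas \ref{avg}(2) and
\ref{marked}(1), this operator has norm at most $Cq^2$ on even vectors in
$\ker\Pi$. Thus $N_1\le o(1)+Cq^2\beta^2\le Cq^2\beta^2$, and \eqref{cubic} is
proved.

Combining \eqref{boch} and \eqref{cubic}, we get
\begin{equation}\label{ray}
\E_j\big\langle(\Phi_j-\tfrac q3)\delta_j,\delta_j\big\rangle
\ge-\eps q\beta^2.
\end{equation}

\smallskip
4) \emph{Removing the known eigenvectors.} By Lemma \ref{avg}(2) and (R1), the
vectors $1$ and $y_j$ are eigenvectors of $\Phi_j$ up to $o(1)$. The second
eigenvalue is $q/3+O(\eps q)$. On $L^2(\M)\ominus\operatorname{span}\{1,y_j\}$,
the norm of $\Phi_j$ is at most $\eps q$.

Since $\tau(\delta_j)=\tau(B_jh)$, estimate \eqref{bessel} gives
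$\E_j|\tau(\delta_j)|^2=o(1)\beta^2$. Our choice of signs implies
$\langle Y_jvZ_j,v\rangle\ge0$ for every $j$. Hence
$\|B_j\|_2^2\le2+C\beta\le9/4$, and
\[ |\langle\delta_j,Y_j\rangle|
   =\big|\tfrac12\|B_j\|_2^2+\tau(Y_jhB_j)\big|
   \le\tfrac34\|\delta_j\|_2+C\beta\|B_j\|_2. \]
It follows that $\E_j|\langle\delta_j,y_j\rangle|^2\le\frac23\beta^2$.

Let $\xi_j$ be the component of $\delta_j$ orthogonal to $1$ and $y_j$. Then
$\E_j\|\xi_j\|_2^2\ge\beta^2/4$, and \eqref{ray} holds with $\xi_j$ in place of
$\delta_j$. So some $\xi_j\ne0$ satisfies
$\langle\Phi_j\xi_j,\xi_j\rangle\ge q(\frac13-\eps)\|\xi_j\|_2^2$. In case (A)
this is a contradiction, so $\beta=0$. In case (B), the component of $\xi_j$ in
$\K_1$ is non-zero and satisfies the same inequality.
\end{proof}

\begin{corollary}\label{vector}
There are $j\le D$ and a unit vector $\xi\in\K_1$ such that
\[ \E_{i\le D}S_{ij}\langle y_i\xi y_i,\xi\rangle\ge q\big(\tfrac13-\eps\big). \]
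\end{corollary}
\begin{proof}
Take $I=\{1,\ldots,D\}$. The function $t\mapsto\dist(Y,\alpha_t(Y))$ is
continuous and vanishes at $0$. At $\pi/2$ it exceeds $1$, by Lemma
\ref{marked}(2). So it takes the value $q$, and case (B) of Theorem
\ref{local} applies.
\end{proof}

\section{Comparison of two generating families}

Now assume that $R$ is regular as well, and that $D\ge d$. We turn the vector
of Corollary \ref{vector} into a unitary which brings most of the $y_i$ close
to the generators $\pm s_l$.

\begin{lemma}\label{pair}
There are $k\le d$ and unit vectors $u,u'\in L^2(\M)$ such that
\[ \frac1D\sum_{i,l}R_{lk}^2\,|\langle y_ius_l,u'\rangle|^2\ge\frac13-\eps. \]
\end{lemma}
\begin{proof}
Apply Lemma \ref{marked}(3) with $\omega_i=S_{ij}$, where $j$ is given by
Corollary \ref{vector}. Regard $U$ as a column over $L^2(\M)$. Then
$\varrho=|U^*|$ is a unit vector in $HS(\F)\otimes\F$. Use Lemma \ref{cs} with
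$A_i=\sigma_i$ and $B_i=\omega_iy_i$. By Lemma \ref{avg}(2) and (R1), the
second factor is at most $\frac13+o(1)$. So the operator
$\Theta\xi=\E_i\sigma_i\xi\sigma_i$ satisfies
\begin{equation}\label{theta}
\langle\Theta\varrho,\varrho\rangle\ge\tfrac13-\eps.
\end{equation}

We show that $\Theta$ is within $Cq$ of its compression to
$HS(\F)\otimes\Omega$. Let $B(\F)$ act on $HS(\F)$ from the left, and put
\[ T=\sum_lR_{lk}(r_l^*\otimes a_l-r_l\otimes a_l^*). \]
Then $T^*=-T$ and $\|T\|\le C$. Left multiplication by $\sigma_i$ is
$[T,y_i\otimes1]$. Write $y_i=\hat a_i+\hat a_i^*$, where $\hat a_i$ are the
creation operators of the family $y$ on $L^2(\M)$. The operators
$G_i=[T,\hat a_i\otimes1]$ form a row of norm at most $C$. Let $\rho$ denote
right multiplication. As in Lemma \ref{avg}(2),
\[ \Theta=\E_i[G_i^*,\rho(\sigma_i)]+o(1). \]
By \eqref{rel},
\[ [G_i^*,\rho(\sigma_i)]
   =\sum_lR_{lk}^2\,[\hat a_i^*,r_l+r_l^*]\,\rho(O_{il})\otimes\kappa_l. \]
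For fixed $i$, the family $[\hat a_i^*,r_l]$ is a bounded row and the family
$[\hat a_i^*,r_l^*]$ is a bounded column. The family $\rho(O_{il})$ commutes
with both, and it is bounded as a row and as a column. So the displayed
operator preserves the degree in the second factor and has norm at most $Cq$
in positive degrees. This proves the assertion about $\Theta$.

The component of $\varrho$ in degree zero is $A\otimes1$, where
$A=(\id\otimes\tau)(\varrho)\ge0$ and $\Tr A=\tau(|U|)\le1$. Now \eqref{theta}
gives
\[ \E_i\sum_lR_{lk}^2\Tr(O_{il}AO_{il}A)\ge\tfrac13-\eps. \]
Diagonalizing $A$, we find unit eigenvectors $u,u'$ with
$\E_i\sum_lR_{lk}^2|\langle O_{il}u,u'\rangle|^2\ge\frac13-\eps$. Finally,
\[ \langle y_ius_l,u'\rangle-\langle O_{il}u,u'\rangle
   =\langle y_ir_l^*u,u'\rangle+\langle y_iu,r_l^*u'\rangle. \]
By Lemma \ref{avg}(1) and \eqref{row}, the squared moduli of these differences
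have sum at most $C$. After division by $D$ this is $o(1)$.
\end{proof}

Since $D\ge d$, the bound of Lemma \ref{pair} is nearly the largest possible.
This forces $u$ and $u'$ to be nearly unitary.

\begin{lemma}\label{linear}
After a unitary conjugation of the family $y$,
$\sum_{i,l}\tau(y_is_l)^2\ge(1-\eps)D$.
\end{lemma}
\begin{proof}
Put $c_{il}=\langle y_ius_l,u'\rangle$ and $z_l=\sum_i\overline{c_{il}}y_i$.
The matrix $c$ has norm at most $C$, by Lemma \ref{avg}(1). By Lemma
\ref{pair},
\[ \lambda:=\E_lR_{lk}^2\|z_l\|_2^2
   =\E_lR_{lk}^2\langle z_lus_l,u'\rangle
   \ge\frac Dd\Big(\frac13-\eps\Big). \]
Let $\gamma=\|u\|_1\|u'\|_1\le1$. Lemma \ref{cs}, and Lemma \ref{avg}(2) for
each of the two families, give
\[ \lambda^2\le(\lambda\gamma+Cq)\big(\tfrac13\gamma+Cq\big). \]
So $\lambda\le\frac13\gamma^2+Cq$. Consequently $D\le(1+\eps)d$ and
$\gamma\ge1-\eps$.

Hence $u$ and $u'$ are within $\eps$ of unitaries. Replace them by these
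unitaries. This changes $c$ by at most $\eps$ in operator norm, so still
$\lambda\ge\frac13-\eps$. Now $z_l$ is the orthogonal projection of the unit
vector $u's_lu^*$ onto the span of the $y_i$. Therefore
$\E_lR_{lk}^2\|u's_lu^*-z_l\|_2^2\le\eps$. Condition (R3) with $t=\eps^{1/3}$
removes the weights:
\[ \E_l\|u's_lu^*-z_l\|_2^2\le\eps. \]

Put $b=uu'^*$. In $L^2$, the element $\E_lz_lbz_l$ is within $\eps$ of
$u'(\E_ls_l^2)u^*$, and hence of $b^*$. By Lemma \ref{avg}(2) it is also within
$Cq$ of a scalar. So $u'$ is within $\eps$ of a unimodular multiple of $u$.
Thus the mean square distance from $s_l$ to the span of the $u^*y_iu$ is at
most $\eps$. Since $D\le(1+\eps)d$, the lemma follows.
\end{proof}

\begin{proposition}\label{close}
After a unitary conjugation of $y$, there are a set $I$ with
$|I|\ge(1-\eps)D$ and an injection $\pi:I\to\{1,\ldots,d\}$ such that
$\|y_j\pm s_{\pi(j)}\|_2\le\eps$ for all $j\in I$, with suitable signs.
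Moreover, the restriction of $S$ to $I$ is adapted to $[R_{\pi(i)\pi(j)}]$.
\end{proposition}
\begin{proof}
Conjugate as in Lemma \ref{linear}. Put $c_{il}=\tau(y_is_l)$,
$\hat y_i=\sum_lc_{il}s_l$ and $G=[c_{il}^2]$. Then
$\|y-\hat y\|_\av\le\eps$ and $\|c\|\le1$. The row and column sums of $G$ are
at most $1$, so $\|G\|\le1$.

By \eqref{four}, $\E_{i,j}S_{ij}\tau(y_iy_jy_iy_j)=q/3+o(1)$. By Lemma
\ref{avg}(2), the operators $\xi\mapsto\E_iS_{ij}y_i\xi y_i$ and
$\xi\mapsto\E_jS_{ij}\hat y_j\xi\hat y_j$ have norm at most $Cq$ on vectors of
trace zero. So we may first replace both factors $y_j$ by $\hat y_j$, and then
both factors $y_i$ by $\hat y_i$, at a total cost of $\eps q$. Since
\[ \tau(\hat y_i\hat y_j\hat y_i\hat y_j)=2(cc^T)_{ij}^2+q(GRG^T)_{ij}, \]
we obtain
\begin{equation}\label{corr}
\E_{i,j}S_{ij}(GRG^T)_{ij}\ge\tfrac13-\eps.
\end{equation}
The Cauchy--Schwarz inequality and (R1) for both matrices give
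\[ \tfrac13-\eps\le D^{-2}\|GRG^T\|_{HS}^2\le D^{-2}\|RG^T\|_{HS}^2
   \le\tfrac13\E_j\sum_lG_{jl}^2+\eta. \]
Hence $\E_j\max_lG_{jl}\ge1-\eps$. On a set $I_0$ of at least $(1-\eps)D$
indices we can therefore choose $\pi(j)$ with $G_{j\pi(j)}\ge1-\eps$. The map
$\pi$ is injective, and $\|y_j\pm s_{\pi(j)}\|_2\le\eps$.

For $i,j\in I_0$ we have $(GRG^T)_{ij}=R_{\pi(i)\pi(j)}+O(\eps)$. Expanding the
square and using \eqref{corr} and (R1), we get
\[ D^{-2}\sum_{i,j\in I_0}(S_{ij}-R_{\pi(i)\pi(j)})^2\le\eps. \]
Delete those $j$ for which the sum over $i$ exceeds $\eps^{1/2}D$. The
remaining set $I$ has the required properties, by (R1) and (R2) for $S$ and
because the Hilbert--Schmidt norm dominates the operator norm.
\end{proof}

\section{Classification of the algebras $\M_Q$}

For a regular matrix $R$, denote by $X^R$ the $R$-correction of the generating
family of $\M_{qR}$.

\begin{lemma}\label{trace}
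The algebra $\A_{qR}$ has a unique tracial state, and $\M_{qR}$ is a
$\mathrm{II}_1$ factor. The tuple $X^R$ has trivial relative commutant in
$\M_{qR}$.
\end{lemma}
\begin{proof}
Since $\E_i(X_i^R)^2=1$, the map $x\mapsto\E_iX^R_ixX^R_i$ preserves every
tracial state and fixes every element commuting with $X^R$. On $\ker\tau$ it
has norm at most $Cq$, both in $\W$ and in $L^2$. Iterating this map proves all
the claims.
\end{proof}

\begin{theorem}\label{main}
There is $q_0>0$ such that for every $q\in(0,q_0]$ there is $\eta>0$ with the
following property. For $\eta$-regular matrices $R$ and $S$, of sizes $d$ and
$D$, the following are equivalent:
\begin{enumerate}
\item $D=d$, and $S_{ij}=R_{\pi(i)\pi(j)}$ for some permutation $\pi$ and all
$i,j$;
\item $\A_{qS}\simeq\A_{qR}$;
\item $\M_{qS}\simeq\M_{qR}$.
\end{enumerate}
Moreover, for every isomorphism $\varphi:\M_{qS}\to\M_{qR}$ there are a
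permutation $\pi$ as in (1), signs, and a unitary $u\in\M_{qR}$ such that
\[ \varphi(X^S_j)=\pm uX^R_{\pi(j)}u^*,\qquad j=1,\ldots,d. \]
\end{theorem}
\begin{proof}
Clearly (1) implies (2), and (2) implies (3) by Lemma \ref{trace}. Let
$\varphi$ be an isomorphism as in (3). It preserves the trace. Passing to its
inverse if necessary, we may assume $D\ge d$. Let $y$ be the image of the
generating family of $\M_{qS}$. We are now in the setting of Section 6.

Take $I$ and $\pi$ from Proposition \ref{close}. By case (A) of Theorem
\ref{local}, the corrections of $(y_i)_{i\in I}$ and $(s_{\pi(i)})_{i\in I}$
are conjugate up to signs. After a further conjugation of $y$, we thus have
$\|y_i\pm s_{\pi(i)}\|=o(1)$ in operator norm for all $i\in I$.

Next we recover the missing indices. Fix any $j\le D$. The operator
$\xi\mapsto\E_{i\in I}S_{ij}y_i\xi y_i$ maps $y_j$ to $\lambda y_j+o(1)$, where
$\lambda=q/3+O(\eps q)$. By the previous paragraph and Lemma \ref{avg}(2), it is
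within $o(1)$ of the self-adjoint diagonal operator
\[ \Delta=\E_{i\in I}S_{ij}\kappa_{\pi(i)}. \]
In degrees at least $2$, the norm of $\Delta$ is at most $q^2$. Its eigenvalue
on $s_l$ is $q\E_{i\in I}S_{ij}R_{\pi(i)l}$. By (R1) and the Cauchy--Schwarz
inequality, the sum of these eigenvalues for two different $l$ is at most
$q(\sqrt2/3+\eps)<q/2$. So at most one of them exceeds $q/4$. As $y_j$ is a
self-adjoint unit vector of trace zero, it follows that
$\|y_j\pm s_l\|_2=o(1)$ for some $l=\pi(j)$.

The $y_j$ are orthonormal, so $\pi$ is injective on $\{1,\ldots,D\}$. Hence
$D=d$. Relabel the $s_l$ so that $\pi$ is the identity. By \eqref{four},
$\max|R_{ij}-S_{ij}|=o(1)$, and in particular $S$ is adapted to $R$.

Apply case (A) of Theorem \ref{local} again, now with all indices. The
$S$-corrections of $y$ and of $s$ are conjugate up to signs, so they have the
same moments $\tau(X_iX_jX_iX_j)$. Proposition \ref{inj} gives $R=S$. The
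$S$-correction of $s$ is then $X^R$, and that of $y$ is a unitary conjugate of
$\varphi(X^S)$. This proves the last claim.
\end{proof}

By Proposition \ref{generic}, Theorem \ref{main} applies outside a subset of
the cube $|q_{ij}|\le q$ whose relative volume is exponentially small in $d$.
The same is true of the slice $q_{ii}=0$, which parametrizes $q_{ij}$-commuting
isometries.

\begin{corollary}
Let $q$ and $R$ be as in Theorem \ref{main}, and let $\operatorname{Aut}(R)$ be
the group of permutations preserving $R$. The tuple $X^R$ generates an
irreducible subfactor of $\M_{qR}$, which every automorphism maps to a unitary
conjugate of itself. There is a split surjective homomorphism
\[ \operatorname{Out}(\M_{qR})\to\{\pm1\}^d\rtimes\operatorname{Aut}(R). \]
\end{corollary}
\begin{proof}
The first claim follows from Lemma \ref{trace} and Theorem \ref{main}. The
theorem also attaches a signed permutation to each automorphism, and we check
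that it is unique. Suppose that $uX^R_ju^*=\omega_jX^R_{\pi(j)}$ with
$\omega_j=\pm1$. Then $u=\E_j\omega_jX^R_{\pi(j)}uX^R_j$, so $u$ is within $Cq$
of a scalar in $L^2$, by Lemma \ref{avg}(2). Hence
$\|s_j-\omega_js_{\pi(j)}\|_2\le Cq$, which forces $\pi(j)=j$ and $\omega_j=1$.

We therefore obtain a homomorphism which is trivial on inner automorphisms. By
the last assertion of Theorem \ref{exist}, it is split by the automorphisms
$s_j\mapsto\pm s_{\pi(j)}$.
\end{proof}

\begin{thebibliography}{BCKW23}

\bibitem[AY81]{AY81} H.~Araki, S.~Yamagami, \emph{An inequality for
Hilbert--Schmidt norm}, Comm. Math. Phys. 81 (1981).

\bibitem[BS94]{BS94} M.~Bo\.zejko, R.~Speicher, \emph{Completely positive maps
on Coxeter groups, deformed commutation relations, and operator spaces},
Math. Ann. 300 (1994).

\bibitem[JSW94]{JSW94} P.~E.~T.~Jorgensen, L.~M.~Schmitt, R.~F.~Werner,
\emph{$q$-canonical commutation relations and stability of the Cuntz algebra},
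Pacific J. Math. 165 (1994).

\bibitem[BKS97]{BKS97} M.~Bo\.zejko, B.~K\"ummerer, R.~Speicher,
\emph{$q$-Gaussian processes: non-commutative and classical aspects},
Comm. Math. Phys. 185 (1997).

\bibitem[Kr\'o00]{Kro00} I.~Kr\'olak, \emph{Wick product for commutation
relations connected with Yang--Baxter operators and new constructions of
factors}, Comm. Math. Phys. 210 (2000).

\bibitem[Nou04]{Nou04} A.~Nou, \emph{Non injectivity of the $q$-deformed von
Neumann algebra}, Math. Ann. 330 (2004).

\bibitem[Avs11]{Avs11} S.~Avsec, \emph{Strong solidity of the $q$-Gaussian
algebras for all $-1<q<1$}, arXiv:1110.4918.

\bibitem[GS14]{GS14} A.~Guionnet, D.~Shlyakhtenko, \emph{Free monotone
transport}, Invent. Math. 197 (2014).

\bibitem[NZ16]{NZ16} B.~Nelson, Q.~Zeng, \emph{An application of free transport
to mixed $q$-Gaussian algebras}, Proc. Amer. Math. Soc. 144 (2016).

\bibitem[KP17]{KP17} A.~Kuzmin, N.~Pochekai, \emph{Faithfulness of the Fock
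representation of $C^*$-algebra generated by $q_{ij}$-commuting isometries},
arXiv:1704.02649.

\bibitem[SW18]{SW18} A.~Skalski, S.~Wang, \emph{Remarks on factoriality and
$q$-deformations}, Proc. Amer. Math. Soc. 146 (2018).

\bibitem[BCKW23]{BCKW23} M.~Borst, M.~Caspers, M.~Klisse, M.~Wasilewski,
\emph{On the isomorphism class of $q$-Gaussian $C^*$-algebras for infinite
variables}, Proc. Amer. Math. Soc. 151 (2023).

\bibitem[Cas23]{Cas23} M.~Caspers, \emph{On the isomorphism class of
$q$-Gaussian $W^*$-algebras for infinite variables}, C. R. Math. 361 (2023).

\bibitem[Kuz23]{Kuz23} A.~Kuzmin, \emph{CCR and CAR algebras are connected via
a path of Cuntz--Toeplitz algebras}, Comm. Math. Phys. 399 (2023).

\bibitem[DY26]{DY26} C.~Ding, Z.~Yang, \emph{Non-isomorphism of $q$-Gaussian
von Neumann algebras in infinite variables}, arXiv:2609.07052.

\bibitem[OAI26]{OAI26} OpenAI, \emph{An isomorphism of the free group factors},
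preprint, September 2026, github.com/openai/math.

\end{thebibliography}
\end{document}
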